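\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{proof}{{\noindent\bf Proof.}}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\ca}{{\mathfrak a}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\vol}{vol}
\begin{document}
\begin{center}
{\Large\bf Classification of the commensurated subgroups\\[1.5mm]
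of $S$-arithmetic groups\\[1.5mm]
via contraction groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent
Margulis and Zimmer conjectured that every infinite commensurated subgroup of an $S$-arithmetic group of higher rank is $S'$-arithmetic for some $S'\sub S$. We prove this over number fields whenever the group of integral points is infinite. If that group is finite, we prove it provided the non-compact local factors are split of rank at least two. The results apply to $\SL_2(\Z[1/p])$, to all irreducible lattices in $\SL_2(\R)\times\SL_2(\R)$, and to all lattices in $\SL_n(\Q_p)$ for $n\geq 3$.
\end{abstract}
{\footnotesize {\em Classification}: 22E40 (primary); 22D05, 22D40, 20G30\\[2mm]
{\em Key words}: commensurated subgroup, $S$-arithmetic group, totally disconnected group, contraction group, module, spectral gap, Hecke operator}\vspace{4mm}

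\begin{center}
{\bf\Large Introduction}
\end{center}
A subgroup $\Lambda$ of a group $\Gamma$ is \emph{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for each $\gamma\in\Gamma$. Let $\K$ be a number field with ring of integers $\cO$, and $\bG$ a simply connected, absolutely almost simple $\K$-group. Write $G_w:=\bG(\K_w)$ for a place $w$. Let $S$ be a set of places (possibly infinite) which contains the archimedean ones. A subgroup $\Gamma\leq\bG(\K)$ is \emph{$S$-arithmetic} if it is commensurable with $\bG(\cO_S)$. It has \emph{higher rank} if the ranks of the groups $G_w$ for $w\in S$ add up to at least~$2$. In the late 1970s, Margulis and Zimmer conjectured the following strengthening of the Normal Subgroup Theorem (see \cite{ShW}):
\begin{itemize}
\item[(MZ)] \emph{If $\Gamma$ is $S$-arithmetic of higher rank, then each commensurated subgroup of $\Gamma$ is finite or $S'$-arithmetic for some $S'\sub S$.}
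\end{itemize}
Venkataramana \cite{Ven} proved this for $\bG(\Z)$ if $\bG$ has $\Q$-rank at least $2$. Shalom and Willis \cite{ShW} proved it for $\K$-split groups, except for $\SL_2$ over $\Q$ and over imaginary quadratic fields. Recently, Shalom, Venkataramana and Willis \cite{SVW} settled the case of non-cocompact lattices in real Lie groups, and obtained $S$-arithmetic results assuming that $\bG(\cO)$ itself has higher rank. Fisher, Mj and van Limbeek \cite{FML} allow cocompact lattices, but treat subgroups which are normal in a lattice. Further cases would follow from the Greenberg--Shalom hypothesis \cite{BFML}. Our first main result requires neither unipotent elements nor property~(T), and $\bG(\cO)$ may have rank one.\\[3mm]
{\bf Theorem A.} \emph{If $\bG(\cO)$ is infinite, then {\rm (MZ)} holds for every $S$-arithmetic subgroup of $\bG(\K)$ of higher rank.}\\[3mm]
Thus an infinite commensurated subgroup of $\SL_2(\Z[1/p])$ has finite index or is commensurable with $\SL_2(\Z)$. By arithmeticity, the theorem also covers all irreducible lattices in connected semisimple Lie groups of higher rank with finite centre and without compact factors (cf.\ \cite[Problem~7.1]{CaM}). These include the cocompact lattices in products of groups of rank one.

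If $\bG(\cO)$ is finite, then the ambient group of $\Gamma$ is totally disconnected, and a different argument is needed.\\[3mm]
{\bf Theorem B.} \emph{Assume that $\bG(\cO)$ is finite, and that $\bG$ is $\K_w$-split of rank at least $2$ for each $w\in S$ such that $G_w$ is non-compact. Then {\rm (MZ)} holds for every $S$-arithmetic subgroup of $\bG(\K)$ of higher rank.}\\[3mm]
In particular, a commensurated subgroup of a lattice in a split simple $p$-adic group of rank at least $2$ is finite or of finite index. Groups of type $G_2$, $F_4$ and $E_8$ split at every finite place, so that (MZ) holds for them without exception. We do not settle the remaining groups with $\bG(\cO)$ finite, nor the analogous problem over function fields.\\[2.5mm]
{\bf Method.} The classification of contraction groups by Gl\"ockner and Willis \cite{GlW} exploits two facts. The module of the inverse of a contractive automorphism is an \emph{integer}, and the indices of successive intersections of compact open subgroups are \emph{monotone}. We apply these ideas in the totally disconnected completion $H$ of $\Gamma$ relative to $\Lambda$. The powers of an automorphism are replaced by the elements of $\Gamma$ met along a typical orbit in the homogeneous space. Monotonicity shows that the growth rate $\kappa$ of the commensuration indices is the mean logarithmic module of a random contraction group. This extends the formula of Baumgartner and Willis \cite{BaW} for the scale. A spectral gap then shows that integrality survives the averaging: $e^\kappa$ is rational. Along a real one-parameter group, this forces $\kappa=0$. At a finite place, we show that $\kappa>0$ would give $\Lambda$ an invariant measure on a flag variety. Finally, Hecke operators are used to prove that a suitable open subgroup of $H$ has property~(T), even if $\Gamma$ does not.\\[2.5mm]
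{\bf Organization of the article.} Section~\ref{secprel} fixes the setting and lists the results we quote. Random contraction groups are constructed in Section~\ref{seccon}. In Sections~\ref{secreal} and~\ref{secpadic} we prove that $\kappa$ vanishes, at infinite and finite places respectively. Section~\ref{secmain} deduces Theorems A and B in four steps. The details of Steps~1 and~2 occupy Sections~\ref{secmeet} and~\ref{secT}. Two known lemmas are proved in the appendix.

\section{Preliminaries}\label{secprel}
Unless the contrary is stated, $S$ is finite and $\Gamma$ is a torsion-free subgroup of finite index in $\bG(\cO_S)$, of higher rank. The non-compact groups $G_w$ with $w\in S$ are called \emph{factors}. We consider two cases.
\begin{itemize}
\item[(A)] There are archimedean factors, and $G$ is their product.
\item[(B)] There are none, and $G=G_v$ is a factor which is split of rank $\geq2$.
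\end{itemize}
Let $G'$ be the product of the remaining factors and $K'\leq G'$ a compact open subgroup. Then $\Gamma$ is a lattice in $G\times G'$. Its commensurated subgroup $\Delta:=\Gamma\cap(G\times K')$ is a finitely generated lattice in $G$. We equip
\[
X:=\Gamma\backslash(G\times G')
\]
with its invariant probability measure. The factors have no proper subgroups of finite index. Hence $\Gamma G_w$ is dense in $G\times G'$ for each factor $G_w$, by strong approximation \cite{PlR}. Thus every factor is ergodic on $X$, and $X/K'=\Delta\backslash G$.

A closed subgroup $Z\leq G\times G'$ has a \emph{spectral gap} if it has no almost invariant vectors in the space $L^2_0(X)$ of functions of mean zero. Equivalently, there are a compact set $\Omega\sub Z$ and a constant $C$ such that
\begin{equation}\label{poinc}
\|\phi\|_2\leq C\sup_{z\in\Omega}\|\phi(\cdot\, z)-\phi\|_2\quad\mbox{for all $\phi\in L^2_0(X)$.}
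\end{equation}
We write $|\cdot|$ for word length with respect to a compact generating set, with a subscript if the group is not $G$ or $G\times G'$. The letter $C$ denotes constants which may change from line to line.

\begin{prop}\label{facts}
The following holds:
\begin{itemize}
\item[\rm(a)] If no factor fixes a non-zero vector in a unitary representation of a product of factors, then the matrix coefficients vanish at infinity.
\item[\rm(b)] Every factor has a spectral gap. So does every closed non-amenable subgroup of an archimedean factor of rank $\geq2$.
\item[\rm(c)] In case {\rm(B)}, let $M\cong\SL_2(\K_v)$ be generated by two opposite root groups. Then $L^2_0(X)$ is a tempered representation of $M$. In particular, the matrix coefficient of ${\rm diag}(t,t^{-1})^{\pm1}$ at two $\SL_2(\cO_v)$-fixed unit vectors is at most $C(1+\log|t|_v)|t|_v^{-1}$ in modulus, for $|t|_v\geq1$.
\item[\rm(d)] $\Gamma$ is finitely generated, and $|\gamma|_\Gamma\leq C|\gamma|$ for $\gamma\in\Gamma$.
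\item[\rm(e)] If a unitary representation $\pi$ of $\Delta$ has no almost invariant vectors, then neither has the induced representation of $G$.
\item[\rm(f)] Let $V$ be a finite-dimensional $\K_w$-vector space. An unbounded subgroup of ${\rm PGL}(V)$ which preserves a probability measure on ${\mathbb P}(V)$ has a reducible subgroup of finite index. If a factor $G_w$ acts algebraically on $V$ and preserves such a measure, then it fixes a non-zero vector.
\item[\rm(g)] Every infinite normal subgroup of $\Gamma$ has finite index.
\end{itemize}
\end{prop}
\begin{proof}
(a) is the Howe--Moore theorem \cite{HoM}. The first part of (b) is due to Clozel \cite{Clo} if $\Gamma=\bG(\cO_S)$, and Lemma~\ref{cover} gives the general case. For the second part, see \cite{Cow}. For (c), see \cite[\S4]{Oh}, and for (d), see \cite{LMR}. In view of (b), part (e) is \cite[III.1.11]{Mar}. Part (f) is Furstenberg's lemma (see \cite[\S3.2]{Zim}), and (g) is the Normal Subgroup Theorem \cite[VIII.2.6]{Mar}.
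\end{proof}

\begin{la}\label{zar}
An infinite commensurated subgroup $\Lambda\leq\Gamma$ is Zariski dense in $\bG$, and unbounded in every archimedean factor.
\end{la}
\begin{proof}
The identity component of the Zariski closure of $\Lambda$ is non-trivial and normalized by $\Gamma$. By Borel's density theorem, it equals $\bG$. If the closure of $\Lambda$ in an archimedean factor $G_w$ were compact, then its Lie algebra would be non-zero and $\Ad(\Gamma)$-invariant. It would thus be the whole Lie algebra of the non-compact, connected group $G_w$, which is absurd.
\end{proof}

We choose a Borel fundamental domain $D$ for $\Delta$ in $G$, normalized to have measure $1$. In case (A), we require each $x\in D$ to have minimal length in $\Delta x$. In case (B), $\Delta$ is cocompact and torsion-free. Here we take $D$ compact and right invariant under the group $K$ of $\cO_v$-points of a split model of $G_v$. In both cases, a bounded set meets only finitely many translates of $D$.

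Define $\delta(x)\in\Delta$ by $x\in\delta(x)D$ for $x\in G$, and $\gamma(x)\in\Gamma$ by $x\in\gamma(x)(D\times K')$ for $x\in G\times G'$. The function $r(x):=|\delta(x)^{-1}x|$ on $\Delta\backslash G=X/K'$ is square integrable. This is clear in case (B). In case (A), we have $|r(xg)-r(x)|\leq|g|$ for $g\in G$, so that the truncations of $r$ have bounded variance by (\ref{poinc}). Proposition~\ref{facts}\,(d) gives
\begin{equation}\label{integ}
|\gamma(x)^{-1}\gamma(xg)|_\Gamma\leq C\bigl(1+r(x)+r(xg)+|g|\bigr)\quad\mbox{for $x,g\in G\times G'$.}
\end{equation}

Fix a symmetric probability measure $\mu$ on $G$ whose density is continuous, compactly supported, and positive on a generating identity neighbourhood. Let $\mu_n$ be the distribution of $\delta(xg)$, where $x$ is uniform in $D$ and $g$ is independent of $x$, with distribution $\mu^{*n}$.

\begin{la}\label{crit}
Let $\pi$ be a unitary representation of $\Delta$ with unit vectors $\xi_n$ such that $\sum_\delta\mu_n(\delta)\langle\pi(\delta)\xi_n,\xi_n\rangle\geq e^{-o(n)}$. Then $\pi$ has almost invariant vectors.
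\end{la}
\begin{proof}
The induced representation $\sigma$ acts by right translation on the maps $\psi$ with $\psi(\delta x)=\pi(\delta)\psi(x)$ which are square integrable on $D$. The sum equals $\langle\sigma(\mu)^n\psi_n,\psi_n\rangle$, where $\psi_n(x):=\pi(\delta(x))\xi_n$. Hence $\|\sigma(\mu)\|=1$. So $\sigma$ has almost invariant vectors, and Proposition~\ref{facts}\,(e) applies.
\end{proof}

\section{Contraction groups along orbits}\label{seccon}
In this section, we express the growth of commensuration indices as the mean value of a module.

Let $\Lambda\leq\Gamma$ be commensurated. The closure $H$ of the image of $\Gamma$ in ${\rm Sym}(\Gamma/\Lambda)$ is a second countable, totally disconnected, locally compact group. The stabilizer $U$ of the trivial coset is compact and open, and its preimage in $\Gamma$ is $\Lambda$ (see \cite[\S3]{ShW}). We suppress the map $\Gamma\to H$ in the notation.

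For a compact open subgroup $A$ and a compact subgroup $B$ of $H$, put
\[
h(A|B):=\log[B:A\cap B].
\]
The index counts the cosets of $A$ which meet $B$. Hence $h(A|B)$ is monotone in $B$, and passes to the limit under decreasing intersections and closures of increasing unions. As for conditional entropy (cf.\ \cite{ChY}), we have
\begin{equation}\label{chain}
h(A\cap A'|B)=h(A'|B)+h(A|A'\cap B).
\end{equation}
Therefore $h(A|B)\leq h(A|A')+h(A'|B)$, and $d(A,B):=h(A|B)+h(B|A)$ is a metric on the set of compact open subgroups. For a closed subgroup $J\leq H$ with Haar measure $\vol_J$ and compact open subgroups $A,B\leq H$, let
\[
\md_J(A,B):=\log\frac{\vol_J(J\cap B)}{\vol_J(J\cap A)}=h(A|J\cap B)-h(B|J\cap A).
\]
This is additive along chains of compact open subgroups, and
\begin{equation}\label{modbd}
-h(B|A)\leq\md_J(A,B)\leq h(A|B).
\end{equation}

Set $U_x:=\gamma(x)U\gamma(x)^{-1}$ for $x\in G\times G'$. Since $U_{\gamma x}=\gamma U_x\gamma^{-1}$, the numerical functions of $x$ considered in this section descend to $X$. By (\ref{integ}), the $L^2$-norm of $d(U_x,U_{xg})$ is a locally bounded function of $g$. The function
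\[
\ell(g):=\int_Xh(U_x|U_{xg})\,dx
\]
is subadditive, and we define $\kappa(a):=\lim_{n\to\infty}\ell(a^n)/n$.

Fix $a\in G$. Let $Z$ be its centralizer in $G\times G'$, and $Z_0\leq Z$ a countable dense subgroup containing $a$. For each finite set $F\sub Z_0$ with $1\in F$, put
\[
V^F_x:=\bigcap_{z\in F}U_{xz},\qquad
\con_F(x):=\overline{\bigcup_{m\geq0}\ \bigcap_{n\geq m}V^F_{xa^n}}\,.
\]
We call $\con(x):=\bigcap_F\con_F(x)$ the \emph{contraction group} of $a$ at $x$. Clearly $\con_F(xa)=\con_F(x)$. For $z\in Z_0$ we have $V^F_{xza^n}\supseteq V^{F\cup zF}_{xa^n}$. Applying this to $z$ and $z^{-1}$, we get $\con(xz)=\con(x)$. Hence
\[
c(x,z):=\md_{\con(x)}(U_x,U_{xz})
\]
satisfies the cocycle identity $c(x,zz')=c(x,z)+c(xz,z')$ on $Z_0$. It is measurable in $x$, as an iterated limit of functions which involve only finitely many groups $U_{xg}$.

\begin{prop}\label{module}
$\int_Xc(x,a)\,dx=\kappa(a)$.
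\end{prop}
\begin{proof}
Fix $F$. Abbreviate $V_n:=V^F_{xa^n}$, $V_{[k,m]}:=\bigcap_{n=k}^mV_n$, $W_m:=\bigcap_{n\geq m}V_n$ and $J:=\con_F(x)$. A bar over $h$ denotes the integral over $X$. Put
\[
u_m:=\bar h(V_0|W_m),\qquad v_m:=\bar h(V_0|V_m).
\]
As $d(U_x,V_0)$ is integrable, $v_m/m\to\kappa(a)$.

{\bf Step 1.} We have $\md_{W_m}(V_0,V_1)=h(V_0|W_m)-h(V_1|W_m)$, and the integral of this function is $u_m-u_{m-1}$. The function converges to $\md_J(V_0,V_1)$ and is dominated by $d(V_0,V_1)$. Thus $u_m/m\to\int\md_J(V_0,V_1)\,dx$.

{\bf Step 2.} The numbers $e_k:=\bar h(V_0|V_{[1,k]})$ decrease to $e_\infty:=\bar h(V_0|W_1)$. By (\ref{chain}) and the invariance of the measure,
\begin{eqnarray*}
e_1+\cdots+e_m&=&\bar h(V_{[0,m]}|V_m)\;=\;v_m+\bar h(V_{[0,m]}|V_0\cap V_m),\\
me_\infty&=&\bar h(V_{[0,m]}|W_m)\;=\;u_m+\bar h(V_{[0,m]}|V_0\cap W_m).
\end{eqnarray*}
Since $W_m\sub V_m$, monotonicity yields $0\leq v_m-u_m\leq\sum_{k=1}^m(e_k-e_\infty)=o(m)$. Hence $\int\md_J(V_0,V_1)\,dx=\kappa(a)$.

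{\bf Step 3.} The difference $\md_J(U_x,U_{xa})-\md_J(V_0,V_1)$ equals $\phi(x)-\phi(xa)$ for the integrable function $\phi(x):=\md_J(U_x,V_0)$. So $\int\md_J(U_x,U_{xa})\,dx=\kappa(a)$. Now let $F$ increase to $Z_0$ and use dominated convergence.
\end{proof}

\section{Rationality of the mean module}\label{secreal}
The contraction group does not change under the centralizer of $a$. We can therefore use a spectral gap of the centralizer to control the cocycle along $a$, in the spirit of \cite{Pop}.

\begin{prop}\label{rational}
Let $a\in G$ generate an unbounded subgroup of a factor, and assume that its centralizer $Z$ has a spectral gap. Then:
\begin{itemize}
\item[\rm(a)] $c(x,a)=\kappa(a)+f(xa)-f(x)$ almost everywhere, for some $f\in L^2_0(X)$.
\item[\rm(b)] $e^{\kappa(a)}$ is a rational number.
\end{itemize}
\end{prop}
\begin{proof}
(a) For $z\in Z_0$, expanding $c(x,a^nz)=c(x,za^n)$ gives
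\[
c(xz,a^n)-c(x,a^n)=c(xa^n,z)-c(x,z).
\]
By (\ref{modbd}), the $L^2$-norm of the left hand side is bounded uniformly in $n$ and locally uniformly in $z$. By continuity, this remains true for $z\in Z$. Hence (\ref{poinc}) and Proposition~\ref{module} show that the functions $c(\cdot,a^n)-n\kappa(a)$ are bounded in $L^2_0(X)$. They are the ergodic sums of $c(\cdot,a)-\kappa(a)$. Thus we can let $-f$ be a weak cluster point of their Ces\`aro means.

(b) The number $e^{c(x,z)}$ is a quotient of two positive integers whose product is at most $e^{d(U_x,U_{xz})}$. Prime factorization gives $c=\sum_pc_p\log p$ with $\Z$-valued cocycles $c_p$, and $\sum_p|c_p(x,z)|\log p\leq d(U_x,U_{xz})$. Let $\kappa_p:=\int c_p(x,a)\,dx$. The proof of (a) yields real functions $f_p$ with
\[
\kappa_p+f_p(xa)-f_p(x)=c_p(x,a)\in\Z .
\]
So $e^{2\pi if_p}$ is an eigenfunction of $a$ with eigenvalue $e^{-2\pi i\kappa_p}$. As $a$ is mixing on $X$ by Proposition~\ref{facts}\,(a), we obtain $\kappa_p\in\Z$. The absolutely convergent sum $\kappa(a)=\sum_p\kappa_p\log p$ therefore has only finitely many non-zero terms.
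\end{proof}

\begin{cor}\label{zeroA}
In case {\rm(A)}, $\ell(g)=o(|g|)$ as $g\to\infty$ in $G$.
\end{cor}
\begin{proof}
Let $(a_t)$ be a non-trivial one-parameter subgroup of a maximal split torus of an archimedean factor. If $G\times G'$ has only one factor, assume that $(a_t)$ lies in the kernel of a root. The centralizer of $(a_t)$ then contains another factor, or is a non-amenable subgroup of a factor of rank $\geq2$. In either case it has a spectral gap. Since $\ell$ is subadditive and locally bounded, $\kappa(a_t)=t\kappa(a_1)$ for $t>0$. By Proposition~\ref{rational}\,(b), this takes only countably many values. Hence $\kappa(a_1)=0$ and $\ell(a_t)=o(t)$. The directions just considered span the Lie algebra of the real split torus. The assertion now follows from subadditivity and the Cartan decomposition.
\end{proof}

\section{Vanishing at split finite places}\label{secpadic}
Throughout this section, we are in case (B). Now $\kappa$ need not vanish, as is shown by $\Lambda=\Gamma\cap(K\times G')$. We prove that this can only happen for bounded~$\Lambda$.

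\begin{prop}\label{zeroB}
If $\Lambda$ is unbounded in $G$, then $\ell(g)=o(|g|)$ as $g\to\infty$ in $G$.
\end{prop}
Let $A$ be the maximal torus of the split model, $\ca_\Z$ its cocharacter lattice, $\ca:=\ca_\Z\otimes\R$ and $\ca^+$ the closed positive chamber. We embed $\ca_\Z$ in $A$ by evaluating at the inverse of a uniformizer, and write it additively in $\ca$ and multiplicatively in $G$. Roots and weights are composed with $\log|\cdot|_v$ and considered as functionals on $\ca$. The Cartan projection $\bar g\in\ca^+$ is defined by $g\in K\bar gK$. Fix a norm $\|\cdot\|$ on $\ca$.

The function $\kappa$ extends from $\ca_\Z$ to a non-negative, convex, positively homogeneous function on $\ca$ which is invariant under the Weyl group. By the Cartan decomposition, it suffices to show that $\kappa=0$. \emph{We assume that $\kappa\neq0$.} Since the Weyl group acts irreducibly, each of its non-zero orbits generates $\ca$ as a convex cone. Hence $\kappa\geq c_0\|\cdot\|$ for some $c_0>0$.

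Call $a\in\ca$ \emph{subregular} if exactly one pair $\pm\alpha$ of roots vanishes at $a$. The function $t\mapsto\kappa(a+t\alpha^\vee)$ is then convex and even. Put
\[
m:=\inf\left\{\frac{\kappa(a+t\alpha^\vee)-\kappa(a)}{\alpha(t\alpha^\vee)}\colon\ \mbox{$a$ subregular, $\alpha(a)=0$, $t>0$}\right\}\geq0 .
\]

\begin{la}\label{convex}
Let $\kappa_0:=\sum_\beta\max(\beta,0)$, where $\beta$ ranges through all roots. Then $\kappa':=\kappa-m\kappa_0$ is convex.
\end{la}
\begin{proof}
By continuity, it suffices to consider lines which meet the walls transversally and only in subregular points. Between the walls, $\kappa_0$ is linear. Let such a line, with direction $u$, cross $\ker\alpha$ at $a$. The derivative of $\kappa_0$ jumps by $2|\alpha(u)|$ there. The one-sided directional derivative $\partial$ of $\kappa$ at $a$ is sublinear and invariant under the reflection $s_\alpha$. So the derivative of $\kappa$ jumps by
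\[
\partial(u)+\partial(-u)=\partial(u)+\partial(-s_\alpha u)\geq\partial(u-s_\alpha u)\geq2m|\alpha(u)|.
\]
Hence all jumps of the derivative of $\kappa'$ are non-negative.
\end{proof}

Let $\ve>0$. Using the Weyl group, rational approximation and scaling, we find a simple root $\alpha$ and a subregular $a\in\ca_\Z\cap\ca^+\cap\ker\alpha$ such that $b:=a+\alpha^\vee$ lies in $\ca^+$ and
\begin{equation}\label{choice}
\kappa(b)-\kappa(a)<(m+\ve)\,\alpha(b).
\end{equation}
Let $M\cong\SL_2(\K_v)$ correspond to $\pm\alpha$. Let $N$ and $N^-$ be generated by the root groups for the roots which are positive, respectively negative, at $a$. Then $Q:=MAN$ is a proper parabolic subgroup of $G$. The centralizer $Z=MA\times G'$ of $a$ has a spectral gap, by Proposition~\ref{facts}\,(c). Let $f$ be as in Proposition~\ref{rational}\,(a), and let $2\rho_Q$ be the sum of the roots in $N$.

The map $x\mapsto U_x$ is right invariant under the open subgroup $K\times K'$. Therefore allowing all finite sets $F\sub Z$ gives no new fields $V^F$, and $\con(x)$ is invariant under all of $Z$. It is also $N$-invariant, since $a^{-n}ua^n\to1$ for $u\in N$, so that $V^F_{xua^n}=V^F_{xa^n}$ for large $n$. Thus the formula for $c$ defines a cocycle on $Q\times G'$. It vanishes on $Q_0:=Q\cap K$.

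\begin{la}\label{chi}
There is a homomorphism $\chi\colon Q\times G'\to\R$, trivial on $MN\times G'$ and on $Q_0$, such that for each $q\in Q\times G'$,
\begin{equation}\label{cob}
c(x,q)=\chi(q)+f(xq)-f(x)\quad\mbox{almost everywhere.}
\end{equation}
On $\ca^+$ we have $\chi\geq2m\rho_Q$ and $\chi\geq c_1\|\cdot\|$, with $c_1>0$ independent of $\ve$.
\end{la}
\begin{proof}
The cocycle $c'(x,q):=c(x,q)-f(xq)+f(x)$ is constant in $x$ for $q=a$. For $z\in Z$, the function $c'(\cdot,z)$ is therefore $a$-invariant, hence constant. For $u\in N$, we get $c'(x,u)=c'(xa^n,a^{-n}ua^n)$, and the $L^2$-norm of the right hand side tends to $0$. This proves (\ref{cob}), with $\chi|_N=0$. Since $M$ and $G'$ are perfect, $\chi$ vanishes on them. Integrating (\ref{cob}) and using (\ref{modbd}), we see that $\chi|_{Q_0}=0$ and $\chi\leq\ell$. Hence $\chi\leq\kappa$ on $\ca$, with equality at $a$.

Put $\chi':=\chi-2m\rho_Q$. Near $a$, we have $\kappa_0=2\rho_Q$ on $\ker\alpha$. So $\chi'\leq\kappa'$ there, with equality at $a$. By Lemma~\ref{convex}, this inequality extends to $\ker\alpha$, and then to $\ca$ because both functions are $s_\alpha$-invariant. For each simple root $\beta\neq\alpha$ we obtain $\chi'(s_\beta a)\leq\kappa'(a)=\chi'(a)$, whence $\chi'(\beta^\vee)\geq0$. Also $\chi'(\alpha^\vee)=0$. Thus $\chi'$ is dominant, and so is $\chi$. In an irreducible root system, non-zero dominant functionals are strictly positive on $\ca^+\setminus\{0\}$. This gives the first inequality. The second follows by compactness, since $\chi(a)\geq c_0\|a\|$.
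\end{proof}

The next lemma compares the cost of moving off the wall with the rate at which $M$ mixes. It is here that temperedness is essential.

\begin{la}\label{moment}
$e^{sf}$ is integrable on $X$ for $s:=1/(m+2\ve)$.
\end{la}
\begin{proof}
Let $h_j(x):=h(U_{xb^{-j}}|U_x)$. By the subadditive ergodic theorem, $h_j/j\to\kappa(b)$ in $L^1(X)$. Let $N_1^-$ be the intersection of $N^-$ with the first congruence subgroup of $K$. As $b\in\ca^+$, we have $b^jN_1^-b^{-j}\sub K$. So $h_j$ is right invariant under $N_1^-\times K'$. By the Iwahori factorization, $I:=Q_0N_1^-\times K'$ is a compact open subgroup, and
\[
\int_{Q_0}h_j(xq)\,dq=\int_Ih_j(xk)\,dk
\]
for the normalized Haar measures. Since $I$ has finitely many orbits on the compact space $X$, these integrals equal $j\kappa(b)+o(j)$ \emph{uniformly in $x$}.

Define $P\phi(x):=\int_{Q_0}\phi(xqb^{-j})\,dq$ for $Q_0$-invariant $\phi\in L^2_0(X)$. By (\ref{cob}), $f$ is such a function. We have $\chi(b)=\chi(a)=\kappa(a)$. So (\ref{cob}) and (\ref{modbd}) give $f(x)-f(xqb^{-j})\leq h_j(xq)-j\kappa(a)$. By (\ref{choice}), it follows that
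\[
f\leq Pf+\tau,\qquad\mbox{where $\tau:=j(m+\ve)\alpha(b)$,}
\]
once $j$ is large.

Next, $\langle P\phi,\phi'\rangle=\langle\phi(\cdot\,b^{-j}),\phi'\rangle$ for $Q_0$-invariant $\phi,\phi'$. Translation by $a$ preserves the $(M\cap K)$-invariant functions. Thus Proposition~\ref{facts}\,(c) yields $\|P\|^2\leq Cj^2e^{-j\alpha(b)}$. Fix $j$ so large that also $e^{s\tau}\|P\|^2<1$. As $P$ preserves inequalities, $f\leq P^nf+n\tau$ for all $n$. By Chebyshev's inequality, the set where $f>1+n\tau$ has measure at most $\|P\|^{2n}\|f\|_2^2$. Summing over $n$ proves the lemma.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{zeroB}.}
The function
\[
\Phi(x):=f(x)+\md_{\con(x)}(U_x,U)
\]
on $G\times G'$ is left invariant under $\Lambda$, because $\Lambda$ normalizes $U$. By (\ref{cob}), it satisfies $\Phi(xq)=\Phi(x)-\chi(q)$ for $q\in Q\times G'$, almost everywhere. After a change on a null set, we can consider $\Phi$ as a function on $G$ with this equivariance under $Q$. Since $\Phi-f$ is bounded on $K\times K'$, Lemma~\ref{moment} shows that $e^{s\Phi}$ is integrable on $K$. Therefore
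\[
\psi(kq):=e^{s\Phi(k)/2-\rho_Q(q)}\qquad(k\in K,\ q\in Q)
\]
is a vector in the quasi-regular unitary representation $\pi_Q$ of $G$ on $L^2(G/Q)$. For $\lambda\in\Lambda$, write $\lambda k\in Kq(\lambda k)$ with $q(\lambda k)\in Q$. The invariance of $\Phi$ gives
\[
\langle\pi_Q(\lambda^{-1})\psi,\psi\rangle=\int_Ke^{s\Phi(k)}\,e^{(s\chi/2-\rho_Q)(q(\lambda k))}\,dk .
\]

Both $\chi$ and $\rho_Q$ are linear combinations of the fundamental weights $\omega$ with $\omega(\alpha^\vee)=0$. Give the irreducible representation of highest weight $\omega$ a $K$-invariant norm, and let $v_\omega$ be a highest weight vector of norm $1$. Then $\omega(q(\lambda k))=\log\|\lambda kv_\omega\|$, and $\log\|\lambda\|=\omega(\bar\lambda)+O(1)$. For a non-zero linear operator $T$, the set of $k\in K$ with $Tkv_\omega=0$ is null. By compactness of the set of operators of norm $1$, it follows that $\omega(q(\lambda k))=\omega(\bar\lambda)+O(1)$ for all these $\omega$ and all $k$ in a set of measure $\geq3/4$, with a bound independent of $\lambda$. Moreover, $\Phi$ is bounded below on a subset of $K$ of measure $\geq1/2$.

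By Lemma~\ref{chi}, $s\chi/2-\rho_Q\geq-C\ve\|\cdot\|$ on $\ca^+$ for small $\ve$, with $C$ independent of $\ve$. (Use the first inequality of that lemma if $m>0$, and the second if $m=0$.) Hence there is $c_\ve>0$ with
\begin{equation}\label{lower}
\langle\pi_Q(\lambda^{-1})\psi,\psi\rangle\geq c_\ve\,e^{-C\ve\|\bar\lambda\|}\quad\mbox{for all $\lambda\in\Lambda$.}
\end{equation}

On the other hand, $\Lambda$ is unbounded and Zariski dense. By Proposition~\ref{facts}\,(f), it preserves no probability measure on $G/Q$, and so it has no almost invariant vectors in $\pi_Q$. There are only finitely many possibilities for $Q$. We can thus find, before choosing $\ve$, a finitely supported symmetric probability measure $\eta$ on $\Lambda$ with $\|\pi_Q(\eta)\|<1$ for all of them. Integrating (\ref{lower}) against $\eta^{*n}$ and letting $n\to\infty$, we get $\|\pi_Q(\eta)\|\geq e^{-C\ve}$, with $C$ independent of $\ve$. For small $\ve$ this is a contradiction.\Punkt

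\section{Proof of Theorems A and B}\label{secmain}
Let $S$ and $\Gamma$ be as in one of the theorems, and $\Lambda\leq\Gamma$ an infinite commensurated subgroup. The finite subgroups of $\bG(\K)$ have bounded order. Hence $\Lambda\cap\bG(\cO_{S_1})$ is infinite for some finite $S_1\sub S$, which we can take of higher rank. Replace $S$ by $S_1$, $\Gamma$ by a torsion-free subgroup of finite index in $\Gamma\cap\bG(\cO_{S_1})$, and $\Lambda$ by its intersection with that subgroup.

For Theorem~A, we are now in case (A). For Theorem~B, the infinite discrete group $\Lambda$ is unbounded in some factor $G_v$, and we are in case (B) with $G:=G_v$. We shall show that \emph{$\Lambda\cap\Delta$ has finite index in $\Delta$}. Lemma~\ref{inter} then shows that the original subgroup is $S'$-arithmetic. Here $S'\sub S$, as that subgroup is bounded at the places outside $S$.

By Corollary~\ref{zeroA} and Proposition~\ref{zeroB}, every commensurated subgroup which is unbounded in $G$ satisfies
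\begin{equation}\label{drift}
\sum_{\delta\in\Delta}\mu_n(\delta)\,d(U,\delta U\delta^{-1})=2\int_G\ell\,d\mu^{*n}=o(n).
\end{equation}

\noindent{\bf Step 1. Reduction to subgroups of {\boldmath$\Delta$}.}\\[1.5mm]
The following lemma is deduced from (\ref{drift}) in Section~\ref{secmeet}.

\begin{la}\label{meet}
$\Lambda\cap\Delta$ is infinite.
\end{la}
The group $\Lambda\cap\Delta$ is commensurated by $\Gamma$, and it is unbounded in $G$ as it is infinite and discrete. We may therefore assume that $\Lambda\leq\Delta$, and (\ref{drift}) still holds. The closure $L=\Delta U$ of $\Delta$ in $H$ is then an open, compactly generated subgroup. Its preimage in $\Gamma$ is $\Delta$.\\[4mm]
{\bf Step 2. Property (T).}\\[1.5mm]
The next result is proved in Section~\ref{secT}.

\begin{prop}\label{propT}
$L$ has Kazhdan's property {\rm(T)}.
\end{prop}

\noindent{\bf Step 3. {\boldmath$L$} has a compact open normal subgroup.}\\[1.5mm]
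Almost invariance under the dense subgroup $\Delta$ can be promoted to $L$ by averaging.

\begin{la}\label{average}
Let $L$ act continuously by affine isometries on a Banach space. Write $P_V$ for averaging over a compact subgroup $V$. For each $\delta\in\Delta$ there is a finite set $F\sub\Delta$, independent of the action, such that for all $\xi$,
\[
\|y\cdot P_U\xi-P_U\xi\|\leq3\max_{\delta'\in F}\|\delta'\cdot\xi-\xi\|\quad\mbox{for all $y\in\delta U$.}
\]
\end{la}
\begin{proof}
Put $U':=\delta U\delta^{-1}$ and $V:=U\cap U'$. Let $F$ consist of $\delta$ and of representatives in $\Delta$ for $V\backslash U$ and $V\backslash U'$. Each of the points $P_U\xi$, $P_V\xi$, $P_{U'}\xi$, $P_{U'}(\delta\cdot\xi)$ differs from the next by at most the above maximum. The last of them is $y\cdot P_U\xi$.
\end{proof}

Let $\pi$ be the unitary representation of $L$ on $L^2(L)$ given by conjugation, and $\xi$ the normalized characteristic function of $U$. Then
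\[
\langle\pi(\delta)\xi,\xi\rangle=e^{-d(U,\delta U\delta^{-1})/2}.
\]
By (\ref{drift}), Jensen's inequality and Lemma~\ref{crit}, $\Delta$ has almost invariant vectors in $\pi$. (This is the spectral argument for Furstenberg's theorem on Lyapunov exponents, cf.\ \cite[\S6]{FuM}.) Their squared moduli are almost $\Delta$-invariant probability densities on $L$. Applying Lemma~\ref{average} in $L^1(L)$ and taking square roots, we obtain almost invariant vectors for the topological group $L$. By Proposition~\ref{propT}, $\pi$ has a non-zero invariant vector.

The corresponding coefficient of the left regular representation is continuous, invariant under conjugation, positive at $1$, and vanishes at infinity. So $L$ has a compact identity neighbourhood which is invariant under conjugation. If $V$ is a compact open subgroup contained in it, then the indices $[yVy^{-1}:V\cap yVy^{-1}]$ are bounded for $y\in L$. By Schlichting's theorem (\cite{Sch}, \cite{BeL}), such a subgroup is commensurable with a normal subgroup of $L$. The closure $W$ of the latter is compact, open and normal.\\[4mm]
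{\bf Step 4. {\boldmath$L$} is compact.}\\[1.5mm]
The elements of $H$ whose $L$-conjugacy class is relatively compact form a subgroup which contains $W$. This subgroup is normalized by $\Gamma$, since $\Gamma$ commensurates $L$. Its preimage in $\Gamma$ contains a subgroup of finite index in $\Lambda$. By Proposition~\ref{facts}\,(g), the preimage has finite index in $\Gamma$. Hence the finitely generated discrete group $L/W$ has a subgroup of finite index all of whose conjugacy classes are finite. Thus $L/W$ is virtually abelian. Having property~(T), it is finite. So $L$ is compact and $[\Delta:\Lambda]=[L:U]<\infty$, as required.\Punkt

\section{The intersection with the smaller lattice}\label{secmeet}
In this section we prove Lemma~\ref{meet}, which completes Step~1.

Suppose that $\Lambda\cap\Delta$ is finite, and hence trivial. By Lemma~\ref{zar} and the Tits alternative, $\Lambda$ contains a free group on two generators. Let $B_R$ be the ball of radius $R$ in this group, so that $\#B_R\geq3^R$. Put
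\[
E_R:=(\Lambda\cap\Delta B_{2R}\Delta)\setminus\{1\}.
\]
The number of left cosets of $\Delta$ in $\Delta\gamma\Delta$ is finite and submultiplicative in $\gamma$. Each coset contains at most one element of $\Lambda$. Hence $\#E_R\leq e^{CR}$.

If $\delta\in\Delta$ and $d(U,\delta U\delta^{-1})<R\log3$, then two elements of $B_R$ lie in the same coset of $\Lambda\cap\delta^{-1}\Lambda\delta$. Their quotient $\lambda$ satisfies $\lambda\in E_R$ and $\delta\lambda\delta^{-1}\in E_R$. By (\ref{drift}) and Markov's inequality, there are positive integers $R_n=o(n)$ for which this happens with $\mu_n$-probability at least $1/2$.

Let $\pi$ be the conjugation representation of $\Delta$ on $\ell^2(\Gamma\setminus\{1\})$, and $\xi_n$ the normalized characteristic function of $E_{R_n}$. Then
\[
\sum_\delta\mu_n(\delta)\langle\pi(\delta)\xi_n,\xi_n\rangle\geq\tfrac12e^{-CR_n}.
\]
By Lemma~\ref{crit}, $\Gamma\setminus\{1\}$ carries probability measures which are asymptotically invariant under conjugation by $\Delta$.

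Let $G_w$ be a factor of $G$, and $V$ the space of traceless $\K_w$-linear endomorphisms of its Lie algebra. For $\gamma\neq1$ in the torsion-free group $\Gamma$, the automorphism $\Ad(\gamma)$ is not scalar. Taking its traceless part defines an equivariant map $\Gamma\setminus\{1\}\to{\mathbb P}(V)$. In the limit, we get a $\Delta$-invariant probability measure on ${\mathbb P}(V)$. Averaging over $G/\Delta$ gives a $G_w$-invariant one. By Proposition~\ref{facts}\,(f), $G_w$ fixes a non-zero element of $V$. This contradicts the absolute irreducibility of the adjoint representation.\Punkt

\section{Proof that {\boldmath$L$} has property (T)}\label{secT}
We now prove Proposition~\ref{propT}, which completes Step~2. Recall that $\Lambda\leq\Delta$ is infinite and commensurated by $\Gamma$. If $G$ is a single factor of rank $\geq2$, then $\Delta$ has property~(T), and so has $L$. We may therefore assume that we are in case (A), and that $G$ has several factors or has rank one.

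\begin{la}\label{cusp}
$|\delta|_L\leq C|\delta|$ for $\delta\in\Delta$. Consequently,
\[
\int_D\int_G|\delta(xg)|_L^2\,d\mu(g)\,dx<\infty .
\]
\end{la}
\begin{proof}
The second assertion follows from the first since $r$ is square integrable. The first is clear if $\Delta$ is cocompact. If $G$ has several factors, it follows from Proposition~\ref{facts}\,(d), applied to $\Delta$. In the remaining case, $\bG$ has $\K$-rank one. By the thick--thin decomposition, $\delta$ is a product of at most $C|\delta|$ elements taken from a finite set and from finitely many groups $N_\Delta:=\bN\cap\Delta$. Here $\bN$ is the unipotent radical of a proper parabolic $\K$-subgroup $\bP$. So it suffices to show that $N_\Delta$ is relatively compact in $H$.

For $u\in N_\Delta$, Proposition~\ref{facts}\,(d) gives $|u^n|_\Gamma=O(\log n)$. The scale on $H$ satisfies $s(u)^n=s(u^n)\leq e^{C|u^n|_\Gamma}$ (see \cite{Wil}), whence $s(u)=1$. By \cite[\S4]{ShW}, a finitely generated nilpotent subgroup of $H$ is flat: one compact open subgroup $V$ satisfies $[uVu^{-1}:V\cap uVu^{-1}]=s(u)$ for all of its elements $u$. Thus $N_\Delta$ normalizes a compact open subgroup $V$.

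By Lemma~\ref{zar}, there is $\lambda\in\Lambda\setminus\bP$ whose image lies in $V$. The Levi subgroup $\bP\cap\lambda^{-1}\bP\lambda$ contains a one-dimensional $\K$-split torus. As $S$ contains a finite place, this torus contains an element $t\in\Gamma$ of infinite order. Let $\bN_2\leq\bN$ be the root group of the double root (trivial if there is none). Then $t$ acts on $\bN/\bN_2$ and $\bN_2$ by scalars $e$ and $e^2$, where $e$ is not a root of unity. Since $\lambda^{-1}\bP\lambda$ is opposite to $\bP$, the element $t':=\lambda t\lambda^{-1}\in\bP$ acts by $e^{-1}$ and $e^{-2}$.

For $u$ in a subgroup of finite index in $N_\Delta$, both $u_1:=t'ut'^{-1}$ and $u_2:=tut^{-1}$ lie in $N_\Delta$. We have
\[
u_1\lambda u_2^{-1}=t'(u\lambda u^{-1})t^{-1}\in t'Vt^{-1}.
\]
Hence all the elements $u_1u_2^{-1}$ lie in the compact set $Vt'Vt^{-1}$. On $\bN_2$, the map $u\mapsto u_1u_2^{-1}$ is multiplication by $e^{-2}-e^2\neq0$. So $N_\Delta\cap\bN_2$ is relatively compact in $H$. Modulo $\bN_2$, the map is multiplication by $e^{-1}-e\neq0$, and its values fill a subgroup of finite index in $N_\Delta/(N_\Delta\cap\bN_2)$. Therefore $N_\Delta$ is relatively compact.
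\end{proof}

Let $L$ act continuously by affine isometries on a real Hilbert space $\cH$, with linear part $\pi$. Consider the measurable $\Delta$-equivariant maps $F\colon G\to\cH$ which are square integrable on $D$. Put $dF(x,g):=F(xg)-F(x)$ and
\[
E(F):=\int_D\int_G\|dF(x,g)\|^2\,d\mu(g)\,dx,\qquad e(\cH):=\inf_FE(F).
\]
If $\xi$ is fixed by $U$, then $x\mapsto\delta(x)\cdot\xi$ has finite energy, by Lemma~\ref{cusp}. Thus $e(\cH)<\infty$.

If $E(F)<\infty$, then $B(g):=dF(\cdot,g)$ is a cocycle for the representation $\sigma$ of $G$ induced from $\pi|_\Delta$, and $\|B(g)\|^2\leq C_\Omega E(F)$ on each compact set $\Omega$. To see this for small $g$, integrate $\|B(g)\|\leq\|B(gy)\|+\|B(y)\|$ over small $y$. The general case follows by subadditivity. Being measurable, $B$ is continuous. It is orthogonal to the $G$-fixed vectors, because $G$ is perfect.

\begin{la}\label{compare}
If $L$ has no almost fixed points in $\cH$, then $e(\cH)>0$. If $e(\cH)>0$, there is a $U$-fixed point $\xi$ with
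\[
\|y\cdot\xi-\xi\|^2\leq C\,e(\cH)\,|y|_L^2\quad\mbox{for all $y\in L$,}
\]
where $C$ does not depend on the action.
\end{la}
\begin{proof}
Let $\zeta$ be the mean of $F$ over a fixed bounded open set $O\sub G$. For $\delta\in\Delta$, the number $\|\delta\cdot\zeta-\zeta\|^2$ is at most the mean of $\|F(\delta x')-F(x)\|^2$ over $x,x'\in O$. This is at most $C\int_{O^{-1}\delta O}\|B(g)\|^2\,dg\leq C_\delta E(F)$. Put $\xi:=P_U\zeta$ and apply Lemma~\ref{average} to a finite generating set of $\Delta$. We get $\|y\cdot\xi-\xi\|^2\leq CE(F)|y|_L^2$, which implies both assertions.
\end{proof}

Suppose that $L$ does not have property~(T). Being compactly generated and second countable, it then has an action as above without almost fixed points \cite[Theorem~6.1]{Sha}. We fix such an action and put $e:=e(\cH)>0$.

\begin{center}{\bf The case of several factors}\end{center}
As $e>0$, the cocycle $B$ is not a limit of coboundaries. The reduced first cohomology of a product of two compactly generated groups vanishes in a unitary representation in which neither of the two fixes a non-zero vector \cite[Theorem~3.1]{Sha}. Hence we can write $G=G_1\times G_2$, where $G_1$ is a factor which fixes a non-zero vector $\psi$ of $\sigma$ orthogonal to the $G$-fixed vectors. After a convolution, $\psi$ is a continuous map $G_2\to\cH$ with $\psi(\delta x)=\pi(\delta)\psi(x)$.

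Since $\Delta$ is dense in $G_2$, the formula $\pi'(g)\psi(x):=\psi(gx)$ defines a continuous orthogonal representation of $G_2$ on the closed span $\cH'$ of the values of $\psi$. It agrees with $\pi$ on $\Delta$. The space $\cH'$ is invariant under $\pi(\Delta)$, hence under $\pi(L)$. So the vectors fixed by open subgroups of $U$ are dense in $\cH'$. Each of them is fixed by a subgroup of finite index in $\Lambda$, which is unbounded in every factor of $G_2$ by Lemma~\ref{zar}. By Proposition~\ref{facts}\,(a), each of them is fixed by $G_2$. Thus $\pi'$ is trivial and $\psi$ is fixed by $G$, a contradiction.

\begin{center}{\bf The case of rank one}\end{center}
Now $G'\neq1$. We use Hecke operators to produce new actions of $L$ with the same energy.

For $\theta\in\Gamma$, the natural map $\Delta\backslash\Delta\theta\Delta\to L\backslash L\theta L$ is a bijection of finite sets. Let $\cH_\theta$ be the affine Hilbert space of maps $\phi\colon L\theta L\to\cH$ with $\phi(yz)=y\cdot\phi(z)$ for $y\in L$. Squared distances are averaged over $L\backslash L\theta L$, and $L$ acts by right translation. An equivariant map $F\colon G\to\cH$ gives an equivariant map $F_\theta\colon G\to\cH_\theta$, determined by $F_\theta(x)(z):=F(zx)$ for $z\in\Delta\theta\Delta$. With $k_g(x):=\|dF(x,g)\|^2$, we have
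\begin{equation}\label{hecke}
\|dF_\theta(x,g)\|^2=T_\theta k_g(x),
\end{equation}
where $T_\theta k(x)$ is the mean of $k(zx)$ over $z\in\Delta\backslash\Delta\theta\Delta$.

On $\Delta\backslash G=X/K'$, the operator $T_\theta$ is translation by the $G'$-component of $\theta^{-1}$, followed by averaging over $K'$. So it preserves integrals, and $E(F_\theta)=E(F)$. By Proposition~\ref{facts}\,(a) and the density of $L^2$ in $L^1$,
\begin{equation}\label{equi}
T_\theta k\to{\textstyle\int k}\quad\mbox{weakly in $L^1(\Delta\backslash G)$, as $\theta\to\infty$ in $G'$.}
\end{equation}

Conversely, let $\Psi\colon G\to\cH_\theta$ be equivariant. Its energy is the normalized integral of $\int\|\Psi(xg)(\theta)-\Psi(x)(\theta)\|^2\,d\mu(g)$ over $(\Delta\cap\theta^{-1}\Delta\theta)\backslash G$. The mean of $\Psi(z^{-1}x)(z)$ over $z\in\Delta\theta\Delta/\Delta$ is an equivariant map $G\to\cH$. By convexity, its energy is at most the same integral. Hence $e(\cH_\theta)=e$ for every $\theta$.

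Let $\xi_\theta\in\cH_\theta$ be as in Lemma~\ref{compare}. Put
\[
b_\theta(\delta):=\delta\cdot\xi_\theta-\xi_\theta,\qquad\Psi_\theta(x):=\delta(x)\cdot\xi_\theta .
\]
Then $d\Psi_\theta(x,g)=b_\theta(\delta(xg))$ for $x\in D$, and $\|b_\theta(\delta)\|^2\leq Ce|\delta|_L^2$. By Lemma~\ref{cusp}, $E(\Psi_\theta)\leq C_1e$ with $C_1$ independent of $\theta$. Fix $F$ with $E(F)\leq e+e/(4C_1)$, and let $B$ be its cocycle.

The differences $d\Psi$ of the maps of finite energy form an affine subspace of the $L^2$-space over $D\times G$. Let $\omega$ be the point of least norm in its closure. Then $\langle\omega,d\Psi\rangle=e$ for all $\Psi$, and so $\|dF_\theta-\omega\|^2\leq e/(4C_1)$. It follows that
\[
\langle dF_\theta,d\Psi_\theta\rangle\geq e/2 .
\]
By Lemma~\ref{cusp} and the Cauchy--Schwarz inequality, there is a bounded set $D_0\sub D$ whose complement contributes at most $e/4$ to this inner product, for all $\theta$. For $x\in D_0$ and $g$ in the support of $\mu$, the element $\delta(xg)$ takes finitely many values $\delta_1,\ldots,\delta_n$. Collecting the terms for each value, we obtain
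\begin{equation}\label{corr}
\sum_{i=1}^n\Bigl\langle\int_GF_\theta\,\phi_i\,,\;b_\theta(\delta_i)\Bigr\rangle\geq e/4\quad\mbox{for all $\theta\in\Gamma$.}
\end{equation}
Here the $\phi_i$ are bounded, compactly supported functions on $G$ with integral zero, which do not depend on $\theta$.

The group $\Lambda':=\Lambda\cap\bigcap_i\delta_i\Lambda\delta_i^{-1}$ fixes $\xi_\theta$ and each $\delta_i\cdot\xi_\theta$. So its linear action fixes each $b_\theta(\delta_i)$. By the equivariance of $F_\theta$, (\ref{corr}) remains valid if $\phi_i$ is replaced by a convex combination of its left translates under $\Lambda'$. Translating $\phi_i$ by $\lambda$ replaces $\int B\phi_i$ with $\sigma(\lambda)\int B\phi_i$. As $\Lambda'$ is unbounded and $B$ is orthogonal to the $G$-fixed vectors, these translates accumulate weakly at $0$, by Proposition~\ref{facts}\,(a). Given $\ve>0$, we may thus assume in (\ref{corr}) that $\|\int B\phi_i\|<\ve$ for each $i$.

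Since $\int\phi_i=0$, formula (\ref{hecke}) gives
\[
\Bigl\|\int_GF_\theta\,\phi_i\Bigr\|^2=-\frac12\int_G\int_G\phi_i(x)\,\phi_i(xg)\,T_\theta k_g(x)\,dx\,dg .
\]
We have $\int k_g=\|B(g)\|^2=\|B(xg)-B(x)\|^2$. By (\ref{equi}) and dominated convergence, the right hand side therefore tends to $\|\int B\phi_i\|^2<\ve^2$ as $\theta\to\infty$ in $G'$. The number $n$ and the bounds on $\|b_\theta(\delta_i)\|$ do not depend on $\theta$ or $\ve$. For small $\ve$, this contradicts (\ref{corr}). Proposition~\ref{propT} is proved.\Punkt

\appendix
\section{Appendix: Two known lemmas}
For the first lemma, compare \cite[\S3]{KlM}.

\begin{la}\label{cover}
If a factor has a spectral gap on $X_1:=\bG(\cO_S)\backslash(G\times G')$, then it has one on $X$.
\end{la}
\begin{proof}
Let $k$ be the degree of $X\to X_1$. By ergodicity, an asymptotically invariant sequence of unit vectors in $L^2_0(X)$ tends weakly to zero. If one exists, we can choose $k+1$ functions which are as close to invariant and to orthonormal as we wish. For a fixed linear combination $\phi$ of them, the quadratic mean of $\phi$ over the fibres is almost invariant on $X_1$. It is therefore $L^2$-close to the constant $\|\phi\|_2$. By polarization, the $k+1$ functions are nearly orthonormal on some fibre. This is impossible, as the fibre has only $k$ points.
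\end{proof}

The second lemma goes back to Venkataramana (see \cite{LuZ}).

\begin{la}\label{inter}
Let $T$ be a finite set of places which contains the archimedean ones, such that $\bG(\cO_T)$ is infinite. Let $\Lambda\leq\bG(\K)$ contain a $T$-arithmetic subgroup $\Lambda_0$. Then $\Lambda$ is $S'$-arithmetic, where $S'$ consists of $T$ and the places at which $\Lambda$ is unbounded.
\end{la}
\begin{proof}
Let $W_0$ and $W$ be the closures of $\Lambda_0$ and $\Lambda$ in the restricted product of the groups $G_w$ for $w\notin T$. By strong approximation, $W_0$ is compact and open. So $W\cap G_w$ is open in $G_w$, and it is normal in the projection $W_w$ of $W$ to $G_w$. Every proper open subgroup of $G_w$ is compact \cite{Pra}. For $w\in S'\setminus T$, it follows that $W_w=G_w$, and then $G_w\sub W$. For $w\notin S'$, the group $W_w$ is compact. For almost all such $w$, $W$ contains the maximal compact subgroup $\bG(\cO_w)$, which therefore equals $W_w$. Hence $\bG(\K)\cap W$ is commensurable with $\bG(\cO_{S'})$. Finally, $\bG(\K)\cap W=\Lambda\,(\bG(\K)\cap W_0)$, and $\Lambda_0$ has finite index in $\bG(\K)\cap W_0$. Thus $\Lambda$ has finite index in $\bG(\K)\cap W$.
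\end{proof}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{BaW} Baumgartner, U. and G.\,A. Willis, \emph{Contraction groups and scales of automorphisms of totally disconnected locally compact groups}, Israel J. Math. {\bf142} (2004).
\bibitem{BeL} Bergman, G.\,M. and H.\,W. Lenstra, \emph{Subgroups close to normal subgroups}, J. Algebra {\bf127} (1989).
\bibitem{BFML} Brody, N., D. Fisher, M. Mj and W. van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.
\bibitem{CaM} Caprace, P.-E. and N. Monod, \emph{Future directions in locally compact groups}, arXiv:1801.05187.
\bibitem{ChY} Chan, T.\,H. and R.\,W. Yeung, \emph{On a relation between information inequalities and group theory}, IEEE Trans. Inform. Theory {\bf48} (2002).
\bibitem{Clo} Clozel, L., \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. {\bf151} (2003).
\bibitem{Cow} Cowling, M., \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, in: Lecture Notes in Math. {\bf739}, Springer, 1979.
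\bibitem{FML} Fisher, D., M. Mj and W. van Limbeek, \emph{Commensurators of normal subgroups of lattices}, arXiv:2202.04027.
\bibitem{FuM} Furman, A. and N. Monod, \emph{Product groups acting on manifolds}, Duke Math. J. {\bf148} (2009).
\bibitem{GlW} Gl\"ockner, H. and G.\,A. Willis, \emph{Classification of the simple factors appearing in composition series of totally disconnected contraction groups}, J. Reine Angew. Math. {\bf643} (2010).
\bibitem{HoM} Howe, R.\,E. and C.\,C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. {\bf32} (1979).
\bibitem{KlM} Kleinbock, D.\,Y. and G.\,A. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. {\bf138} (1999).
\bibitem{LMR} Lubotzky, A., S. Mozes and M.\,S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES {\bf91} (2000).
\bibitem{LuZ} Lubotzky, A. and R.\,J. Zimmer, \emph{Arithmetic structure of fundamental groups and actions of semisimple Lie groups}, Topology {\bf40} (2001).
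\bibitem{Mar} Margulis, G.\,A., ``Discrete Subgroups of Semisimple Lie Groups,'' Springer, 1991.
\bibitem{Oh} Oh, H., \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. {\bf113} (2002).
\bibitem{PlR} Platonov, V. and A. Rapinchuk, ``Algebraic Groups and Number Theory,'' Academic Press, 1994.
\bibitem{Pop} Popa, S., \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. {\bf21} (2008).
\bibitem{Pra} Prasad, G., \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France {\bf110} (1982).
\bibitem{Sch} Schlichting, G., \emph{Operationen mit periodischen Stabilisatoren}, Arch. Math. {\bf34} (1980).
\bibitem{Sha} Shalom, Y., \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. {\bf141} (2000).
\bibitem{SVW} Shalom, Y., T.\,N. Venkataramana and G.\,A. Willis, \emph{The Margulis--Zimmer conjecture for non-uniform arithmetic groups}, arXiv:2607.17078.
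\bibitem{ShW} Shalom, Y. and G.\,A. Willis, \emph{Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity}, Geom. Funct. Anal. {\bf23} (2013).
\bibitem{Ven} Venkataramana, T.\,N., \emph{On Zariski dense subgroups of arithmetic groups}, J. Algebra {\bf108} (1987).
\bibitem{Wil} Willis, G.\,A., \emph{The structure of totally disconnected, locally compact groups}, Math. Ann. {\bf300} (1994).
\bibitem{Zim} Zimmer, R.\,J., ``Ergodic Theory and Semisimple Groups,'' Birkh\"auser, 1984.
\end{thebibliography}}
\end{document}
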